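\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.02in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\setlist{nosep}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\G}{\mathcal G}
\newcommand{\Typ}{\mathsf S}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title{\bfseries Almost Unperforation and Amenability\\ for Ample Groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
R\o rdam and Sierakowski asked whether clopen type semigroups are almost unperforated. We show that amenability is the exact dividing line. The type semigroup of every second-countable Hausdorff topologically amenable ample groupoid is almost unperforated, with no assumption of minimality, principality or existence of invariant measures. Conversely, every nonamenable such groupoid with compact unit space has an extension in which almost unperforation fails, even with Borel pieces. In particular, a countable group is amenable if and only if all its type semigroups are almost unperforated. The first implication develops the three-to-two method of Glasner--Liu and Elek--Tim\'ar. The second reverses that method, using Marks's games on an invariant random forest.
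\end{abstract}

\tableofcontents

\section{Introduction}

Type semigroups were introduced by Tarski to explain the relation between paradoxical decompositions and invariant measures; see \cite{TW}. With arbitrary pieces, Hall's marriage theorem yields the cancellation law $na\leq nb\Rightarrow a\leq b$. With clopen or Borel pieces this law can fail. Its natural replacement is \emph{almost unperforation}:
\begin{equation}\label{eq:au}
 (n+1)a\leq nb\quad\Longrightarrow\quad a\leq b\qquad(n\geq1).
\end{equation}

R\o rdam and Sierakowski \cite[Section~5]{RS} used \eqref{eq:au} to characterize purely infinite crossed products, and raised the question whether it holds for the clopen type semigroup of every Cantor action. The same hypothesis appears in the later work of B\"onicke--Li and Rainone--Sims on ample groupoids \cite{BL,RaS}. For minimal groupoids it is equivalent to dynamical comparison \cite{ABBL}. For general groupoids it also concerns clopen sets which are null for every invariant probability measure.

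Ara and Exel \cite{AE} found actions of free groups which violate \eqref{eq:au}. Wehrung \cite{Wehrung} gave a general realization theory, and Boldrini--Prasad \cite{BP} obtained minimal topologically free counterexamples. Two questions remain. Does amenability always imply \eqref{eq:au}? Do counterexamples require free subgroups, or does nonamenability alone produce them? We answer both.

Write $\Typ(\G)$ for the clopen type semigroup of $\G$. An \emph{extension} of $\G$ is a transformation groupoid $\G\ltimes Y$, where $Y$ is a compact metrizable zero-dimensional $\G$-space mapping onto the unit space.

\begin{theorem}[Amenability and almost unperforation]\label{thm:main}
For a second-countable Hausdorff ample groupoid $\G$ with compact unit space, the following conditions are equivalent:
\begin{enumerate}
\item $\G$ is topologically amenable;
\item the type semigroup of every extension of $\G$ is almost unperforated;
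\item for some $d\geq3$, the implication $da\leq2b\Rightarrow a\leq b$ holds in the type semigroup of every extension of $\G$.
\end{enumerate}
Amenability implies almost unperforation of $\Typ(\G)$ also when the unit space is only locally compact.
\end{theorem}

Two recent papers supply the starting point. Glasner and Liu \cite{GL} proved dynamical comparison for all zero-dimensional compact actions of countably infinite amenable groups, by way of the implication
\begin{equation}\label{eq:32}
 3a\leq2b\quad\Longrightarrow\quad a\leq b.
\end{equation}
Elek and Tim\'ar \cite{ET} proved \eqref{eq:32} for principal amenable ample groupoids, and deduced \eqref{eq:au} for the minimal ones. In their argument, amenability selects an edge at each vertex of a three-regular tree, with no edge selected twice. We carry out this selection in the presence of isotropy, and then pass from \eqref{eq:32} to \eqref{eq:au} without minimality. The converse says that the selection on trees cannot be made under any weaker hypothesis than amenability.

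\subsection*{The Borel form of the result}

A group acting on a set has a type semigroup for each invariant ring of subsets. Equidecompositions use finitely many pieces from the ring.

\begin{theorem}[Groups]\label{thm:groups}
For a countable group $\Gamma$, the following conditions are equivalent:
\begin{enumerate}
\item $\Gamma$ is amenable;
\item for every action of $\Gamma$ on a set, the type semigroup of every invariant ring of subsets is almost unperforated;
\item implication \eqref{eq:32} holds in the Borel type semigroup of every free Borel action of $\Gamma$ on a standard Borel space.
\end{enumerate}
\end{theorem}

Our counterexamples rely on the determinacy method of Marks \cite{Marks}. The idea of playing his games inside an auxiliary graph, and then using measurability of the winner, comes from Brandt, Chang, Greb\'ik, Grunau, Rozho\v n and Vidny\'anszky \cite{BCGGRV}. Our auxiliary graph is provided by the measurable solution of von Neumann's problem due to Gaboriau--Lyons \cite{GabLy}, in the form proved by Bowen--Hoff--Ioana \cite{BHI}. No free subgroup is needed. The extensions we construct are not minimal, and we make no claim about comparison for minimal actions of nonamenable groups.

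\subsection*{Applications}

\paragraph{Tarski's alternative.}
Let $\G$ be a second-countable Hausdorff amenable ample groupoid and let $a\in\Typ(\G)$. Then either $2a\leq a$, or some additive map $\Typ(\G)\to[0,\infty]$ sends $a$ to $1$. Indeed, if there is no such map, Tarski's theorem for commutative monoids \cite{TW} gives $(n+1)a\leq na$ for some $n$. Iteration gives $(n+1)(2a)\leq na$, and \eqref{eq:au} applies. For amenable groups and for principal groupoids, this particular consequence can already be extracted from \eqref{eq:32}.

\paragraph{Nonsimple crossed products.}
Consider a Cantor action of a countable exact group which is topologically free on every closed invariant subset. Assuming almost unperforation, \cite[Theorem~5.4]{RS} shows that three properties are equivalent: every clopen set is paradoxical, the reduced crossed product is purely infinite, and it is traceless. Theorem~\ref{thm:main} makes this unconditional for amenable actions.

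\paragraph{Almost finite groupoids.}
Ara--B\"onicke--Bosa--Li \cite{ABBL} studied whether almost finiteness gives almost unperforation without minimality. In general it does not. Elek \cite{Elek} constructed a principal almost finite ample groupoid which is not amenable. Its extensions are principal and almost finite, since clopen tilings pull back. By Theorem~\ref{thm:main}, one of them violates \eqref{eq:au}.

\medskip
Section~\ref{sec:prelim} translates type inequalities into matching problems. Sections~\ref{sec:amenable} and~\ref{sec:nonamenable} treat the two directions and can be read independently.

\section{Preliminaries: from type semigroups to matchings}\label{sec:prelim}

\paragraph{Groupoids.}
Throughout, $\G$ is second countable, Hausdorff and ample. Its unit space $X$ is compact unless stated otherwise. We write $s,r$ for source and range, $\G_x=s^{-1}(x)$, and $1_x$ for the unit at $x$. Isotropy is allowed, so the map $r$ from $\G_x$ to the orbit of $x$ need not be injective. For $V\subseteq X$, let $\Sat(V)$ be the union of the orbits meeting $V$. It is open when $V$ is open.

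\paragraph{The type semigroup.}
Put $[m]=\{1,\ldots,m\}$ and $mA=A\times[m]$. The \emph{amplification} $\G\times[m]^2$ has unit space $mX$. For clopen subsets $A,B$ of an amplification, a \emph{clopen injection} $A\to B$ is an injective map of the form
\[
 x\longmapsto r(\gamma(x)),\qquad s(\gamma(x))=x,
\]
where $\gamma$ is a continuous choice of arrows. We regard $\gamma$ as part of the data. If $\gamma$ is Borel with relatively compact image, we speak of a \emph{bounded Borel injection}.

The semigroup $\Typ(\G)$ consists of the classes $[A]$ modulo bijective clopen injections, with disjoint union as addition. The inequality $[A]\leq[B]$ means that there is a clopen injection $A\to B$. Compactness gives
\begin{equation}\label{eq:sat}
 A\subseteq\Sat(V)\quad\Longrightarrow\quad[A]\leq\ell[V]\ \text{ for some }\ell\geq1
\end{equation}
for clopen $A,V$. Amplification changes neither the type semigroup nor amenability. Thus any finitely many types may be assumed to have representatives in $X$.

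\paragraph{Topological amenability.}
The groupoid is \emph{topologically amenable} if, for every compact $K\subseteq\G$ and $\varepsilon>0$, there is a continuous compactly supported $\xi:\G\to[0,1]$ with
\begin{equation}\label{eq:amenable}
 \sum_{h\in\G_x}\xi(h)=1\quad(x\in X),
 \qquad
 \sum_{h\in\G_{s(g)}}|\xi(h)-\xi(hg^{-1})|<\varepsilon\quad(g\in K).
\end{equation}
After uniform approximation and renormalization, $\xi$ may be taken locally constant. Pulling back $\xi$ shows that extensions of amenable groupoids are amenable. Our general reference is \cite{ADR}.

\paragraph{Clopen matchings.}
A clopen injection $J:pA\to qB$ defines a bipartite multigraph with left side $A$ and right side $B$. Its edge $(x,i)$ joins $x$ to the $B$-coordinate of $J(x,i)$. Left degrees equal $p$ and right degrees are at most $q$. Fixing the two sheet numbers divides the edges into finitely many partial homeomorphisms between clopen sets.

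A \emph{clopen matching} is a clopen set of pairwise disjoint edges. We identify it with the clopen injection $M:\dom M\to B$ which it defines. An \emph{augmenting path} joins an unmatched left vertex to an unmatched right vertex, using edges alternately outside and inside $M$. We use the following result of Glasner--Liu \cite[Section~3]{GL}, in the form given in \cite[Section~4.2]{ET}. It requires neither amenability nor freeness.

\begin{lemma}[Augmentation]\label{lem:augment}
Let a bipartite multigraph between compact zero-dimensional spaces be given by finitely many homeomorphisms between clopen subsets. For every clopen matching $M_0$ and every $k$, there is a clopen matching $M$ which covers all vertices covered by $M_0$ and has no augmenting path with at most $k$ left vertices.
\end{lemma}

\section{The amenable case}\label{sec:amenable}

In this section $\G$ is topologically amenable.

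\begin{theorem}\label{thm:positive}
The semigroup $\Typ(\G)$ is almost unperforated.
\end{theorem}

We first establish \eqref{eq:32}. We then show that a fractional matching can be made integral if a reserve is available in every relevant orbit. Large orbits have room for such a reserve. Small orbits are matched directly.

\subsection{The three-to-two principle with isotropy}

The division into a tree part and a part with finite certificates follows \cite{GL,ET}. Because of isotropy, having a cycle of points is not an open condition. We therefore define the tree part using arrows.

\begin{proposition}\label{prop:32}
In $\Typ(\G)$, the inequality $3a\leq2b$ implies $a\leq b$. Consequently, $3^ha\leq2^hb$ implies $a\leq b$ for every $h\geq1$.
\end{proposition}

\begin{proof}
The second assertion follows by applying the first $h$ times. For the first, fix a clopen injection $J:3A\to2B$.

\medskip\noindent\textit{The tree part.}
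Call the elements of $3A$ \emph{ports}. If $J(x,i)=(y,j)$, call $y$ the \emph{target} of the port $(x,i)$. The port is \emph{free} if $(y,3-j)$ is outside the range of $J$. Otherwise $(y,3-j)=J(x',i')$, and $(x',i')$ is the \emph{opposite} port. The arrows implementing $J$ then give an arrow $e(x,i)$ from $x$ to $x'$. It depends continuously on the port, and $e(x',i')=e(x,i)^{-1}$.

Let $H$ be the multigraph on $A$ whose edges are the pairs of opposite ports. A walk is \emph{reduced} if it never leaves a vertex by the port through which it has just arrived. Multiplying the arrows along a walk gives an arrow of $\G$. Call $x$ \emph{marked} if it has a free port, or if some nonempty reduced walk from $x$ has a unit as its arrow. The marked vertices form an open set, since the units are open in $\G$. Hence the union $Z$ of the components of $H$ without marked vertices is closed.

Define a graph $\widehat H$ on $s^{-1}(Z)$ by joining $h$ to $h\,e(s(h),i)^{-1}$ for $i\in[3]$. Distinct reduced walks from a point of $Z$ have distinct arrows. Otherwise, following one and then the reverse of the other would, after reduction, mark that point. Thus all components of $\widehat H$ are three-regular trees. The range map is constant on each component.

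\medskip\noindent\textit{Selection on the tree part.}
Choose a locally constant $\xi$ as in \eqref{eq:amenable}, with $\varepsilon=1/2$ and with $K$ containing all $e(x,i)$. By compactness, there is $m$ such that every range fibre contains at most $m$ points of $\supp\xi$. So for $t>0$, the components of the subgraph of $\widehat H$ induced on $\{\xi>t\}$ have at most $m$ vertices.

For $\xi(h)>t$, let $\beta_t(h,i)$ be the proportion of the vertices of the component of $h$ which lie in the $i$-th branch at $h$. For $x\in Z$ put
\[
 f(x,i)=\sum_{h\in\G_x}\int_0^{\xi(h)}\beta_t(h,i)\,dt.
\]
This function is locally constant on $Z$. Indeed, partition $\supp\xi$ into finitely many compact-open bisections. The term coming from one bisection is determined by the port numbers and the values of $\xi$ along walks of length at most $m$, and these are locally constant in $x$.

The three branches at $h$ are disjoint, so
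\begin{equation}\label{eq:vertex}
 f(x,1)+f(x,2)+f(x,3)\leq1.
\end{equation}
Let $(x,i)$ and $(x',i')$ be opposite, and write $e=e(x,i)$. If $t<\min\{\xi(h),\xi(he^{-1})\}$, then the edge between $h$ and $he^{-1}$ splits their component in two, and $\beta_t(h,i)+\beta_t(he^{-1},i')=1$. Therefore
\begin{equation}\label{eq:edge}
 f(x,i)+f(x',i')\geq\sum_{h\in\G_x}\min\{\xi(h),\xi(he^{-1})\}>\frac34.
\end{equation}

At each $x\in Z$ select the first port with $f\leq1/3$. It exists by \eqref{eq:vertex}, and \eqref{eq:edge} prevents two opposite ports from both being selected. Extend the selection to a locally constant function $A\to[3]$, and discard all pairs of opposite selected ports. What remains is a clopen matching $M_0$. It covers $Z$, because $Z$ is a union of components of $H$.

\medskip\noindent\textit{The remaining vertices.}
The set $U=A\setminus\dom M_0$ is compact and disjoint from $Z$. Hence there is $N$ such that every $x\in U$ is within $H$-distance $N$ of a free port or of a nonempty closed reduced walk of length at most $N$.

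In the first case, take a simple path from $x$ to the vertex with the free port. In the second, take a cycle contained in the closed walk, possibly a loop or two parallel edges, and a shortest path from $x$ to it. Let $S$ be the resulting vertex set, so $|S|\leq2N+1$. Assign to each vertex of $S$ its forward port, directed along the path and then into the free port or around the cycle. The targets define an injection $j:S\to B$. Every left neighbour of a point of $j(S)$ belongs to $S$.

Suppose that a matching $M$ leaves $x$ unmatched. Then $M^{-1}\circ j$ is a partial injection of $S$ whose range omits $x$. Its iterates starting at $x$ are distinct, so they stop at a vertex whose $j$-image is unmatched. This gives an augmenting path with at most $2N+1$ left vertices.

Apply Lemma~\ref{lem:augment} to $M_0$ with $k=2N+1$. The resulting matching covers both $\dom M_0$ and $U$, and hence $[A]\leq[B]$.
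\end{proof}

\subsection{Absorption into a reserve}

The next lemma isolates the absorption argument of \cite{GL,ET}. The constants $N$ and $\ell$ are arbitrary.

\begin{lemma}[Reserve]\label{lem:reserve}
Let $a,b,\rho\in\Typ(\G)$. If $Na\leq Nb$ and $a\leq\ell\rho$ for some $N,\ell\geq1$, then $a\leq b+\rho$.
\end{lemma}

\begin{proof}
Write $a=[A]$, $b=[B]$, and fix a clopen injection $J:NA\to NB$. Choose $h\geq1$ with $2^h\geq N\ell$, and put $q=3^h$. By Lemma~\ref{lem:augment}, the multigraph of $J$ has a clopen matching $M$ with no augmenting path having at most $q$ left vertices. Put
\[
 U=A\setminus\dom M,\qquad T=(M^{-1}\times\id_{[N]})\circ J.
\]
Then $T$ is a partial clopen injection of $NA$ whose range misses $NU$.

The iterates $T,\ldots,T^q$ are defined on all of $NU$. Indeed, a first failure would give a walk $x_0,y_0,\ldots,x_{k-1},y_{k-1}$ with $k\leq q$, with both ends unmatched, and with $M(x_{i+1})=y_i$. Erasing the portions between repeated left vertices would leave a forbidden augmenting path.

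Since $T$ is injective and its range misses $NU$, the sets $T^i(NU)$, $0\leq i\leq q$, are pairwise disjoint. Thus
\[
 3^h[U]\leq(q+1)N[U]\leq Na\leq N\ell\rho\leq2^h\rho.
\]
Proposition~\ref{prop:32} gives $[U]\leq\rho$. The matching gives $[A\setminus U]\leq b$.
\end{proof}

\subsection{Completion of the matching}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Let $A,B\subseteq X$ be clopen and let $J:(n+1)A\to nB$ be a clopen injection. Put $L=2n+2$.

\medskip\noindent\textit{Small orbits.}
Let $F$ be the union of the orbits containing fewer than $L$ points of $B$. Every point outside $F$ has a clopen neighbourhood admitting $L$ clopen injections into $B$ with disjoint ranges. In particular, $F$ is closed.

The multigraph of $J$ satisfies Hall's condition, by counting edges. Choose a clopen matching $M$ with no augmenting path having at most $L$ left vertices. For an orbit $O\subseteq F$ we have
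\begin{equation}\label{eq:small}
 (n+1)|A\cap O|\leq n|B\cap O|<nL.
\end{equation}
By Hall's theorem in this finite orbit, an unmatched point of $A\cap O$ would start an augmenting path with fewer than $L$ left vertices. Hence $M$ covers $A\cap F$.

Put $V_0=B\setminus\ran M$. By \eqref{eq:small}, every orbit in $F$ which meets $A$ also meets $V_0$. We can therefore choose a clopen set $C_0$ with
\[
 A\cap F\subseteq C_0\subseteq\dom M\cap\Sat(V_0).
\]

\medskip\noindent\textit{A reserve for the other points.}
Cover the compact set $A\setminus C_0$ by finitely many clopen sets $W_j$, each with $L$ clopen injections into $B$ having disjoint ranges. Treat the $W_j$ in order. In $W_j$, retain the points none of whose $L$ images is an image of a point retained earlier. Let $R_i$ be the union of the $i$-th images of all retained points.

The sets $R_1,\ldots,R_L\subseteq B$ are clopen, disjoint and of one type $\rho$. Put $R=\bigcup_iR_i$. Every point of every $W_j$, retained or not, has an image in $R$. Hence
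\[
 A\setminus C_0\subseteq\Sat(R)=\Sat(R_1).
\]
Now define
\[
 C=\{x\in C_0:M(x)\notin R\},\qquad U=A\setminus C,\qquad V=B\setminus M(C),
\]
and let $c,u,v$ be their types. Then $[A]=c+u$ and $[B]=c+v$. Moreover,
\begin{equation}\label{eq:inclusions}
 U\subseteq\Sat(R_1),\qquad R\subseteq V,\qquad C\subseteq\Sat(V).
\end{equation}
It remains to prove $u\leq v$.

\medskip\noindent\textit{Removing the matched part.}
By \eqref{eq:sat} and \eqref{eq:inclusions}, there is $\ell\geq1$ with $c\leq\ell v$. The hypothesis gives $(n+1)u+nc\leq nv+nc$. Applying this inequality $t$ times, we obtain
\[
 t(n+1)u+nc\leq tnv+nc\leq(tn+n\ell)v.
\]
For $t=2n\ell$ this yields
\begin{equation}\label{eq:slack}
 n\ell L\,u\leq n\ell(L-1)\,v.
\end{equation}
Write $v=v'+\rho$, where $v'=[V\setminus R_1]$. The sets $R_2,\ldots,R_L$ show that $(L-1)\rho\leq v'$, and so $(L-1)v\leq Lv'$. With $N=n\ell L$, inequality \eqref{eq:slack} now gives $Nu\leq Nv'$.

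By \eqref{eq:sat} and \eqref{eq:inclusions}, a multiple of $\rho$ dominates $u$. Lemma~\ref{lem:reserve} therefore gives $u\leq v'+\rho=v$.
\end{proof}

The theorem extends at once to locally compact unit spaces. An inequality $(n+1)a\leq nb$ is witnessed in the reduction of $\G$ to a compact-open set of units, and this reduction is amenable.

\section{The nonamenable case}\label{sec:nonamenable}

\begin{theorem}\label{thm:negative}
Suppose that $\G$ is not topologically amenable, and let $d\geq3$. There are an extension $\G\ltimes Y$ and clopen sets $A,B$ in an amplification of $Y$ such that
\[
 d[A]=2[B],
\]
but there is no bounded Borel injection $A\to B$.
\end{theorem}

The space $Y$ will consist of $d$-regular trees drawn in the source fibres of $\G$. The sets $A$ and $B$ will represent their vertices and edges. An injection $A\to B$ selects an incident edge at each vertex, without conflicts. We show that such a selection is incompatible with the existence of a measure-preserving forest of large degree.

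\subsection{A forest from nonamenability}

We use two theorems. First, a second-countable Hausdorff \'etale groupoid is topologically amenable if it is amenable with respect to every quasi-invariant measure \cite[Theorem~3.3.7]{ADR}. Second, every ergodic nonamenable probability-measure-preserving countable equivalence relation has a class-bijective measure-preserving extension which contains the orbits of a free measure-preserving action of $\mathbb F_2$ \cite[Theorem~A]{BHI}.

\begin{lemma}\label{lem:cocycle}
There are a free measure-preserving Borel action of $\mathbb F_{2d}$ on a standard probability space $(\Omega,\nu)$, a Borel map $\pi:\Omega\to X$, and a Borel cocycle assigning an arrow $c(w,\omega)$ from $\pi(\omega)$ to $\pi(w\omega)$, such that $w\mapsto c(w,\omega)$ is injective for every $\omega$.
\end{lemma}

\begin{proof}
Choose a quasi-invariant measure $\mu$ for which $\G$ is nonamenable. Over each $x\in X$, label the arrows of $\G_x$ independently and uniformly from $[0,1]$. The groupoid acts on these labellings by translation, and acts freely on the injective ones. The resulting equivalence relation is nonamenable: otherwise, integrating its Reiter functions over the labels would give Reiter functions for $(\G,\mu)$.

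This relation has a Borel homomorphism to $\G$ which sends only diagonal pairs to units. That property survives restrictions and class-bijective extensions.

Pass to the Maharam extension. It preserves a $\sigma$-finite measure, and is still nonamenable because $\mathbb R$ is amenable. Its restriction to some set of finite measure is nonamenable, and so is some ergodic component of that restriction. Apply \cite[Theorem~A]{BHI} to this component, restrict the action to a subgroup $\mathbb F_{2d}\leq\mathbb F_2$, and discard an invariant null set.

The homomorphism to $\G$ gives $\pi$ and $c$. If $c(w,\omega)=c(w',\omega)$, then the pair $(w\omega,w'\omega)$ is sent to a unit. Thus $w\omega=w'\omega$, and $w=w'$ by freeness.
\end{proof}

The free generators make $\Omega$ into a $4d$-regular forest, with each edge oriented from $\omega$ to $\sigma\omega$ for a generator $\sigma$. Fix compact-open sets $K_1\subseteq K_2\subseteq\cdots$ exhausting $\G$.

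\begin{lemma}\label{lem:core}
There are a Borel set $\Omega_1\subseteq\Omega$ of positive measure, a compact-open set $K\subseteq\G$, and integers $R_m$ such that, for every $\omega\in\Omega_1$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $c(\sigma,\omega)\in K$ for every free generator $\sigma$;
\item $c(w,\omega)\in K_m$ implies $|w|\leq R_m$, for all $w$ and $m$;
\item $\omega$ has at least $2d-1$ neighbours in $\Omega_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each source fibre meets $K_m$ in a finite set. By injectivity of the cocycle, for each $\omega$ only finitely many $w$ satisfy $c(w,\omega)\in K_m$. Choosing $K$ and the $R_m$ large enough, with summable losses of measure, we obtain (i) and (ii) on a Borel set $\Omega_0$ of measure greater than $1-1/(2d)$.

Measure a set of edges by half the integral of its degree function. Each of the $2d$ generators contributes edges of measure greater than $1-1/d$ inside $\Omega_0$. The total therefore exceeds $2d-2$.

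Delete all vertices of degree at most $2d-2$, and repeat this countably many times. Charging each deleted edge to an endpoint deleted at the same step shows that the total loss of edge measure is at most $2d-2$. So the set $\Omega_1$ of surviving vertices has positive measure. The degree of each surviving vertex stabilizes at a value of at least $2d-1$.
\end{proof}

\subsection{The space of trees}

Let $Y$ consist of the pairs $(x,T)$, where $x\in X$ and $T\subseteq\G_x\times\G_x$ is a set of oriented edges, possibly empty, with the following properties. The vertices of $T$ are the endpoints of its edges.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every $(h,h')\in T$ satisfies $h'h^{-1}\in K$.
\item The underlying unoriented multigraph is $d$-regular and has no cycles.
\item If $h,h'$ are vertices and $h'h^{-1}\in K_m$, then their distance in $T$ is at most $R_m$.
\end{enumerate}
By (c), a nonempty $T$ is a single tree.

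For each pair of compact-open bisections, record whether they contain arrows $h,h'$ with $(h,h')\in T$. Together with $x$, these data embed $Y$ in $X\times\{0,1\}^{\mathbb N}$. Since $\G$ is Hausdorff, the set of sources over which two compact-open bisections agree is clopen. The consistency of the data and conditions (a)--(c) are therefore closed conditions. Thus $Y$ is compact, metrizable and zero-dimensional. It maps onto $X$ and carries the continuous action
\[
 g\cdot(s(g),T)=(r(g),Tg^{-1}).
\]

Partition $K$ into compact-open bisections $D_1,\ldots,D_p$, and put
\begin{align*}
 A&=\{(x,T):1_x\text{ is a vertex of }T\},\\
 B&=\{((x,T),i):(1_x,h)\in T\text{ for some }h\in D_i\},\\
 B'&=\{((x,T),i):(h^{-1},1_x)\in T\text{ for some }h\in D_i\}.
\end{align*}
These sets are clopen. Translation by $D_i$ on the $i$-th sheet carries $B$ onto $B'$. Exactly $d$ points of $B\sqcup B'$ lie over each point of $A$, and none lie over any other point. Hence
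\[
 d[A]=[B]+[B']=2[B].
\]

\begin{lemma}[From injections to selections]\label{lem:selection}
Suppose that there is a bounded Borel injection $\Phi:A\to B$. Then there is a Borel $\G$-equivariant rule by which, for every $(x,T)\in Y$, each vertex of $T$ \emph{takes} at least one incident edge and no edge is taken by both endpoints. If $\Phi$ is clopen, the rule is continuous.
\end{lemma}

\begin{proof}
Write $\Phi(y)=(\gamma(y)\cdot y,i(y))$, with $\gamma(y)\in K_m$ for a fixed $m$. Given $y=(x,T)$ and a vertex $h$ of $T$, let $\Phi_y(h)$ be the edge which leaves $\gamma(h\cdot y)h$ and has index $i(h\cdot y)$.

The map $\Phi_y$ is injective. Indeed, $\Phi_y(h)=\Phi_y(h')$ implies $\Phi(h\cdot y)=\Phi(h'\cdot y)$, so $h\cdot y=h'\cdot y$. The equality $\gamma(h\cdot y)h=\gamma(h'\cdot y)h'$ then gives $h=h'$. By (c), the edge $\Phi_y(h)$ starts within distance $R_m$ of $h$ in $T$.

Send one unit of flow from every vertex $h$ to the midpoint of $\Phi_y(h)$, along the geodesic in $T$. Only finitely many of these paths meet any edge. For an edge $e$ at $h$, let $\varphi(h,e)\in\mathbb Z$ be the net flow from $h$ to the midpoint of $e$. Each vertex emits one unit and each midpoint absorbs at most one. Thus
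\[
 \sum_{e\ni h}\varphi(h,e)=1,
 \qquad
 \varphi(h,e)+\varphi(h',e)\leq1\quad(e=\{h,h'\}).
\]
Let $h$ take $e$ when $\varphi(h,e)\geq1$. The two displayed relations give the required properties. The rule is equivariant and uses boundedly many values of $\gamma$ and $i$, so it has the asserted regularity.
\end{proof}

\subsection{The game}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
Suppose that a bounded Borel injection $A\to B$ exists, and fix the rule from Lemma~\ref{lem:selection}.

Let $\tau$ be a $d$-regular subtree of the forest on $\Omega_1$, and let $\omega$ be one of its vertices. The injection $w\omega\mapsto c(w,\omega)$ carries $\tau$ to an oriented tree in $\G_{\pi(\omega)}$. Distances in $\tau$ agree with distances in the ambient forest. So Lemma~\ref{lem:core} and the cocycle identity show that this tree satisfies (a)--(c). It defines a point $y(\omega,\tau)\in Y$, and
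\[
 y(w\omega,\tau)=c(w,\omega)\cdot y(\omega,\tau)
\]
whenever $w\omega$ is a vertex of $\tau$. By equivariance, the rule specifies which vertices of $\tau$ take which edges, independently of the base point.

\medskip\noindent\textit{The rules.}
For adjacent $\omega,\omega'\in\Omega_1$, define a game $\Game(\omega,\omega')$ in which two players build a $d$-regular subtree containing the edge $e=\{\omega,\omega'\}$. The player \emph{Near} builds the side of $e$ containing $\omega$, and \emph{Far} builds the other side.

In round $0$, Near chooses $d-1$ further neighbours of $\omega$. In round $j\geq1$, Far first chooses $d-1$ children for every vertex on its side at distance $j$ from $\omega$. Near then does the same on its side. All vertices are chosen in $\Omega_1$, which is possible by Lemma~\ref{lem:core}(iii). Near wins if $\omega$ takes $e$ in the resulting tree.

The payoff is Borel, jointly in the edge and the play, so the game is determined \cite{Martin}. Call $(\omega,\omega')$ \emph{lost} if Far has a winning strategy.

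For each generator or inverse generator $\sigma$, the set of $\omega$ for which $(\omega,\sigma\omega)$ is lost is $\nu$-measurable. For a clopen injection this is elementary. By continuity, compactness and (c), the outcome is decided in boundedly many rounds, so the set is Borel. In general, the existence of a winning strategy for either player is a $\mathbf\Sigma^1_2$ condition, and Borel determinacy proves that the two conditions are complementary. The set is thus absolutely $\mathbf\Delta^1_2$, and such sets are universally measurable \cite{FN}. The same observation is used in \cite{BCGGRV}.

\medskip\noindent\textit{At most $d-1$ pairs starting at a given vertex are lost.}
Suppose that $(\omega,\omega_1),\ldots,(\omega,\omega_d)$ are lost, with the $\omega_i$ distinct. Play these $d$ games at once, with Far following a winning strategy in each. In the $i$-th game, Near opens with the vertices $\omega_k$, $k\neq i$. In every later round it copies the moves which Far has just made in the other games.

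All $d$ plays produce the same tree. In that tree, $\omega$ takes none of its edges, contrary to Lemma~\ref{lem:selection}.

\medskip\noindent\textit{Every edge is lost in at least one direction.}
Otherwise, by determinacy, Near has winning strategies in both $\Game(\omega,\omega')$ and $\Game(\omega',\omega)$. Play them against each other. In round $j\geq1$ of either game, let Far copy Near's move from round $j-1$ of the other. This is legal: a vertex on the side of $\omega'$ has distance $j$ from $\omega$ exactly when it has distance $j-1$ from $\omega'$.

Both plays produce the same tree. In that tree, both endpoints take $\{\omega,\omega'\}$, again contrary to Lemma~\ref{lem:selection}.

\medskip\noindent\textit{Counting the edges.}
The action preserves $\nu$. Lemma~\ref{lem:core}(iii) and the last two steps therefore give
\[
 \frac{2d-1}{2}\,\nu(\Omega_1)
 \leq\frac12\int_{\Omega_1}\deg_{\Omega_1}(\omega)\,d\nu
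 \leq\int_{\Omega_1}\bigl|\{\omega':(\omega,\omega')\text{ is lost}\}\bigr|\,d\nu
 \leq(d-1)\,\nu(\Omega_1).
\]
This is impossible, since $\nu(\Omega_1)>0$.
\end{proof}

\subsection{The two characterizations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extensions of amenable groupoids are amenable, so Theorem~\ref{thm:positive} gives (1)$\Rightarrow$(2). Taking $n=2$ in \eqref{eq:au} gives (2)$\Rightarrow$(3), and Theorem~\ref{thm:negative} gives (3)$\Rightarrow$(1). The locally compact case was treated at the end of Section~\ref{sec:amenable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $\Gamma$ be amenable. An inequality $(n+1)a\leq nb$ involves finitely many members of the ring. They generate a countable invariant Boolean algebra. The action on its Stone space is amenable, so Theorem~\ref{thm:positive} gives $a\leq b$ with pieces from this algebra. A member of the algebra which is contained in a member of the ring belongs to the ring. This proves (1)$\Rightarrow$(2), and (3) is a special case of (2).

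Every countably infinite group has a free continuous Cantor action with an invariant probability measure \cite{HM}. If $\Gamma$ is nonamenable, such an action is not topologically amenable, as one sees by integrating \eqref{eq:amenable}. The extension supplied by Theorem~\ref{thm:negative} with $d=3$ is again a free action of $\Gamma$, and it violates (3).
\end{proof}

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{0pt}

\bibitem{ADR} C.~Anantharaman-Delaroche and J.~Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem{ABBL} P.~Ara, C.~B\"onicke, J.~Bosa and K.~Li, The type semigroup, comparison, and almost finiteness for ample groupoids, \emph{Ergodic Theory Dynam. Systems} 43 (2023).

\bibitem{AE} P.~Ara and R.~Exel, Dynamical systems associated to separated graphs, graph algebras, and paradoxical decompositions, \emph{Adv. Math.} 252 (2014).

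\bibitem{BP} P.~Boldrini and A.~Prasad, Topologically free minimal actions without dynamical comparison, arXiv:2607.01896.

\bibitem{BL} C.~B\"onicke and K.~Li, Ideal structure and pure infiniteness of ample groupoid $C^*$-algebras, \emph{Ergodic Theory Dynam. Systems} 40 (2020).

\bibitem{BHI} L.~Bowen, D.~Hoff and A.~Ioana, von Neumann's problem and extensions of non-amenable equivalence relations, \emph{Groups Geom. Dyn.} 12 (2018).

\bibitem{BCGGRV} S.~Brandt, Y.-J.~Chang, J.~Greb\'ik, C.~Grunau, V.~Rozho\v n and Z.~Vidny\'anszky, On homomorphism graphs, \emph{Forum Math. Pi} 12 (2024).

\bibitem{Elek} G.~Elek, Qualitative graph limit theory. Cantor dynamical systems and constant-time distributed algorithms, arXiv:1812.07511.

\bibitem{ET} G.~Elek and \'A.~Tim\'ar, The almost finite--purely infinite dichotomy for minimal amenable ample groupoids, arXiv:2610.06713.

\bibitem{FN} J.~E.~Fenstad and D.~Normann, On absolutely measurable sets, \emph{Fund. Math.} 81 (1974).

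\bibitem{GabLy} D.~Gaboriau and R.~Lyons, A measurable-group-theoretic solution to von Neumann's problem, \emph{Invent. Math.} 177 (2009).

\bibitem{GL} E.~Glasner and C.~Liu, Comparison and almost finiteness for actions of amenable groups, arXiv:2609.23702.

\bibitem{HM} G.~Hjorth and M.~Molberg, Free continuous actions on zero-dimensional spaces, \emph{Topology Appl.} 153 (2006).

\bibitem{Marks} A.~S.~Marks, A determinacy approach to Borel combinatorics, \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{Martin} D.~A.~Martin, Borel determinacy, \emph{Ann. of Math.} 102 (1975).

\bibitem{RaS} T.~Rainone and A.~Sims, A dichotomy for groupoid $C^*$-algebras, \emph{Ergodic Theory Dynam. Systems} 40 (2020).

\bibitem{RS} M.~R\o rdam and A.~Sierakowski, Purely infinite $C^*$-algebras arising from crossed products, \emph{Ergodic Theory Dynam. Systems} 32 (2012).

\bibitem{TW} G.~Tomkowicz and S.~Wagon, \emph{The Banach--Tarski paradox}, second edition, Cambridge University Press, 2016.

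\bibitem{Wehrung} F.~Wehrung, \emph{Refinement monoids, equidecomposability types, and Boolean inverse semigroups}, Lecture Notes in Math. 2188, Springer, 2017.

\end{thebibliography}

\end{document}
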